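\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathscr C}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title[Horocycle integrals at the critical regularity]{Asymptotics of horocycle ergodic integrals at the critical regularity}
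\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how regular an observable must be for its horocycle averages on a compact hyperbolic surface to have an asymptotic expansion. Flaminio and Forni proved the expansion in the Sobolev spaces $W^s$ with $s>3$, and Ravotti obtained H\"older continuous coefficients in $W^6$. We prove it for all $s>1$, with H\"older coefficients and with a H\"older coboundary as remainder, and we extend it to the endpoint Besov space $B^1_{2,1}$. This is optimal: the expansion holds in $W^{s,p}$ if and only if $s>\max\{1,2/p\}$, and it fails for a generic $\sC^1$ function. We also find the exact rate of equidistribution for H\"older observables of every exponent $\alpha\in(0,1)$.
\end{abstract}

\maketitle

\section{Introduction}

The horocycle flow on the unit tangent bundle $M$ of a compact hyperbolic surface slides each vector along its strong stable manifold for the geodesic flow. Furstenberg \cite{Fur} proved that it is uniquely ergodic, so the time averages of a continuous function converge uniformly to its mean. The speed of convergence depends on the small eigenvalues of the Laplacian and on the regularity of the function. The first dependence is well understood. This paper is about the second.

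Burger \cite{Bur} obtained a polynomial rate for functions with three derivatives in $L^2$. Flaminio and Forni \cite{FlaFo} classified the invariant distributions of the flow and deduced an asymptotic expansion of the averages for $f\in W^s(M)$, $s>3$. Bufetov and Forni \cite{BuFo} expressed its terms through H\"older cocycles, for $s>11/2$, and derived limit theorems. Ravotti \cite{Rav} recovered these results from an ordinary differential equation that goes back to Ratner \cite{Rat} and Burger, and showed that the coefficients are H\"older functions of the base point. His main theorem concerns $\sC^2$ eigenfunctions of the Casimir operator, and it implies the expansion for $f\in W^6(M)$. Non-compact surfaces are treated in \cite{FlaFo,Str}, and a power law for $\sC^3$ observables in variable curvature is proved in \cite{AdBa}. To our knowledge, $s>3$ is the lowest regularity at which the expansion has been established. Rates for H\"older observables have been obtained by smoothing, with a loss in the exponent; see for instance \cite[\S5]{MaWe}.

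A horocycle has codimension two in $M$, so a function in $W^s(M)$ can be integrated along it only if $s>1$. We show that this necessary condition is sufficient. For every $s>1$ the full expansion holds, its coefficients are H\"older continuous, and its remainder is the increment of a H\"older function along the orbit. The expansion persists in the Besov space $B^1_{2,1}(M)$. We then identify exactly the Sobolev spaces $W^{s,p}$ and the H\"older spaces in which it holds. Below the threshold, we find the exact rate for $\alpha$-H\"older functions, $0<\alpha<1$. For Lipschitz functions our answer is incomplete. When there are no eigenvalues in $(0,1/4]$, we prove that the rate is $O(\sqrt{\log T/T})$ and is not $O(1/\sqrt T)$, but we do not determine its order.

The proof starts from the same differential equation as \cite{Bur,Rav}. In \cite{Rav} its forcing term is bounded by the supremum of a derivative of $f$, which already costs $5/2$ derivatives in $L^2$. We instead keep the solution in the form $\cG f=-(X^2+X+\square)^{-1}Vf$. The Casimir identity shows that each unit-time piece of $\cG f$ varies slowly along horocycles, and we bound it by a Sobolev inequality on a long thin box whose shape depends on the Casimir parameter. Sobolev inequalities rescaled by the geodesic flow have been used for other purposes by Bernstein and Reznikov \cite{BeRe} and by Flaminio, Forni and Tanis \cite{FFT}. The failure in $\sC^1$ is proved by adding test functions at many scales, as in the lower bound of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} for random matchings. Almost periodicity plays here the role that independence plays there.

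\subsection{Organisation of the paper}

Section \ref{sec:statement} states the expansion (Theorem \ref{thm:main}), its optimality (Theorem \ref{thm:optimal}) and the rates for rough observables (Theorem \ref{thm:holder}). In Section \ref{sec:reduction} we reduce the expansion to pointwise bounds for $\cG$. These bounds, which are the core of the paper, are proved in Section \ref{sec:green}. Theorems \ref{thm:main}, \ref{thm:holder} and \ref{thm:optimal} are proved in Sections \ref{sec:proof}, \ref{sec:rough} and \ref{sec:optimal}, respectively.

\section{Statement of the main results}\label{sec:statement}

\subsection{Preliminaries and notation}

Let $\Gamma$ be a cocompact lattice in $\PSL(2,\R)$, and let $M=\Gamma\backslash\PSL(2,\R)$, with invariant probability measure $\vol$. The matrices
\[
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
X=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad
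V=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
satisfy $[X,U]=U$, $[X,V]=-V$ and $[U,V]=2X$. Acting on the right, they generate the horocycle flow $h_t$, the geodesic flow $\phi_t$ and the unstable horocycle flow $h^{\mathrm u}_t$. We give $M$ the Riemannian metric in which they are orthonormal. We have
\begin{equation}\label{eq:comm}
\phi_t\circ h_s=h_{e^{-t}s}\circ\phi_t,\qquad U(f\circ\phi_t)=e^{-t}(Uf)\circ\phi_t,\qquad V(f\circ\phi_t)=e^{t}(Vf)\circ\phi_t .
\end{equation}
The Casimir operator $\square=-X^2+X-UV$ commutes with the action of the group, and
\begin{equation}\label{eq:casimir}
UV=-(X^2-X+\square),\qquad VU=-(X^2+X+\square).
\end{equation}

The space $L^2(M)$, whose norm we denote by $\|\cdot\|$, is the orthogonal sum of the eigenspaces $H_\mu$ of $\square$. We write $f_\mu$ for the component of $f$ in $H_\mu$. The set $\Spec(\square)$ of eigenvalues is discrete. Its positive part $\sigma_+$ consists of the nonzero eigenvalues of the Laplacian of the surface, and the other eigenvalues have the form $n-n^2$ with $n\geq1$ an integer. We put
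\[
\nu=\sqrt{1-4\mu}\in\R_{\geq0}\cup i\R_{>0},\qquad \br\mu=(1+|\mu|)^{1/2}.
\]
Let $\mu_1=\min\sigma_+$ and
\[
a=\tfrac12\big(1-\Re\sqrt{1-4\mu_1}\big)\in(0,\tfrac12].
\]
Let $\varepsilon_0=1$ if $1/4\in\sigma_+$, and $\varepsilon_0=0$ otherwise.

The elliptic operator $\Delta=-X^2-\frac12(U^2+V^2)$ commutes with $\square$ and defines the Sobolev norms $\|f\|_{W^s}=\|(1+\Delta)^{s/2}f\|$. For $j\geq0$, let $\Pi_j$ be the spectral projection of $(1+\Delta)^{1/2}$ on $[2^j,2^{j+1})$. The Besov space $\cB=B^1_{2,1}(M)$ is defined by the norm
\[
\|f\|_{\cB}=\sum_{j\geq0}2^j\|\Pi_jf\|.
\]
We have $W^s\subset\cB\subset W^1$ for every $s>1$, and $\|f\|_\cB\leq C\|f\|^{1/2}\|f\|_{W^2}^{1/2}$. We write $W^{s,p}$ for the Bessel potential spaces and $B^1_{2,q}$ for the other Besov spaces, and refer to \cite{Tri} for their standard properties. Constants $C,c>0$ depend only on $\Gamma$ and on the regularity exponents involved.

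We study the ergodic averages
\[
A_f(x,T)=\frac1T\int_0^Tf(h_tx)\diff t,\qquad x\in M,\quad T\geq1,
\]
and we write $x_T=\phi_{\log T}(x)$. A function $f\in\cB$ need not be continuous. We will see that $A_f$ nevertheless has a continuous representative, and we always use that one.

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $f\in\cB$. There exist continuous functions $\cD^\pm_\mu f$, for $\mu\in\sigma_+$, and $g$ on $M$, and a continuous function $\cR f$ on $M\times[1,\infty)$, all linear in $f$, such that for all $x\in M$ and $T\geq1$
\begin{equation}\label{eq:expansion}
\begin{split}
A_f(x,T)={}&\vol(f)+\sum_{\mu\in\sigma_+\setminus\{1/4\}}\Big(T^{-\frac{1+\nu}2}\,\cD^+_\mu f(x_T)+T^{-\frac{1-\nu}2}\,\cD^-_\mu f(x_T)\Big)\\
&+\varepsilon_0T^{-\frac12}\Big(\cD^+_{1/4}f(x_T)+\log T\;\cD^-_{1/4}f(x_T)\Big)+\frac{\cW f(x,T)+\cR f(x,T)}T,
\end{split}
\end{equation}
where
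\[
\cW f(x,T)=\int_0^\infty\big(g(\phi_th_Tx)-g(\phi_tx)\big)\diff t .
\]
The function $\cD^\pm_\mu f$ depends only on $f_\mu$, and $g$ depends only on $f_0$. Moreover, the following hold.
\begin{itemize}
\item[(i)] The series $\sum_{\mu}|\cD^\pm_\mu f(x)|$ converges uniformly, and its sum is at most $C\|f\|_\cB$.
\item[(ii)] We have
\[
|\cW f(x,T)|\leq C(1+\log T)\|f_0\|_\cB,\qquad |\cR f(x,T)|\leq C\sqrt{1+\log T}\,\|f\|_\cB .
\]
\item[(iii)] If $f\in W^s$ with $s>1$, and $0<\alpha<\min\{s-1,a\}$, then
\[
\cR f(x,T)=w(h_Tx)-w(x),\qquad\text{with}\qquad \|w\|_{\sC^\alpha}+\|g\|_{\sC^\alpha}\leq C\|f\|_{W^s},
\]
and $\sum_\mu|\cD^\pm_\mu f(x)-\cD^\pm_\mu f(y)|\leq C\|f\|_{W^s}\,d(x,y)^\alpha$ for all $x,y\in M$.
\item[(iv)] Each $\cD^\pm_\mu f$ is H\"older continuous with exponent $\frac{1\mp\Re\nu}2$, except for $\cD^+_{1/4}f$, which has every exponent less than $\frac12$. For $\mu\neq1/4$, the exponent cannot be improved unless the function vanishes identically.
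\end{itemize}
\end{theorem}

For $\mu>1/4$, the sine and cosine coefficients of \cite{Rav} are linear combinations of ours. Since $\sC^2\subset W^2$, Theorem \ref{thm:main} contains the expansions of \cite[Theorems 1 and 2]{Rav}, although our constants are not explicit. Even for smooth $f$, it removes the factor $\log T$ from the remainder given there at $\mu=1/4$. Part (iii) also shows that a zero-average $f\in W^s$, $s>1$, with $g=0$ and all $\cD^\pm_\mu f=0$, is the coboundary of a H\"older function. The bound on $\sum_\mu\|\cD^\pm_\mu f\|_\infty$ that \cite{Rav} gives for $s=6$ holds for $s>2$; see Remark \ref{rem:sup}.

\subsection{Optimality}

The terms of \eqref{eq:expansion} that can exceed $T^{-1/2}$ in order form the finite sum
\[
\cM f(x,T)=\sum_{\mu\in\sigma_+,\ \mu<1/4}T^{-\frac{1-\nu}2}\cD^-_\mu f(x_T)+\varepsilon_0T^{-\frac12}\log T\;\cD^-_{1/4}f(x_T),
\]
which is zero when $\mu_1>1/4$. By Lemma \ref{lem:finite} below, $\cM f$ is defined for every $f\in W^1$. Set
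\[
\cE f(x,T)=\sqrt T\,\big(A_f(x,T)-\vol(f)-\cM f(x,T)\big).
\]
We call a function space \emph{admissible} if, for smooth $f$, the quantity $\sup_{x,\,T\geq1}|\cE f(x,T)|$ is bounded by a constant times the norm of $f$ in that space. This is a weak consequence of the expansion. In particular, $\cB$ is admissible.

\begin{theorem}\label{thm:optimal}
\begin{itemize}
\item[(i)] Let $1<p<\infty$ and $s>0$. The space $W^{s,p}$ is admissible if and only if $s>\max\{1,2/p\}$. In that case Theorem \ref{thm:main} holds for $f\in W^{s,p}$, with all norms of $f$ and $f_0$ replaced by $\|f\|_{W^{s,p}}$, and with some $\alpha>0$ in part (iii).
\item[(ii)] The space $B^1_{2,q}$ is admissible if and only if $q=1$.
\item[(iii)] The space $\sC^\alpha$ is admissible if and only if $\alpha>1$. For a residual set of real functions $f\in\sC^1(M)$, we have
\[
\limsup_{T\to\infty}|\cE f(x,T)|=\infty\qquad\text{for almost every }x\in M.
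\]
\end{itemize}
\end{theorem}

\subsection{H\"older and Lipschitz observables}

For $0<\alpha<1$, let
\[
d_\alpha(x,T)=\sup\big\{|A_f(x,T)-\vol(f)|:\|f\|_{\sC^\alpha}\leq1\big\}.
\]
Define $d_1$ in the same way with the Lipschitz norm. Up to constants, $d_1(x,T)$ is the Wasserstein distance between $\vol$ and the uniform measure on the orbit segment.

\begin{theorem}\label{thm:holder}
Let $x\in M$ and $T\geq1$.
\begin{itemize}
\item[(i)] If $0<\alpha<1$, then $cT^{-\alpha/2}\leq d_\alpha(x,T)\leq CT^{-\min\{\alpha/2,\,a\}}$.
\item[(ii)] If $f$ is Lipschitz, then $|\cE f(x,T)|\leq C\sqrt{1+\log T}\,\|f\|_{\mathrm{Lip}}$. If $\mu_1>1/4$, then
\[
cT^{-1/2}\leq d_1(x,T)\leq CT^{-1/2}\sqrt{1+\log T}.
\]
\end{itemize}
\end{theorem}

For $\alpha\leq2a$, part (i) gives the exact order along every orbit. For $\alpha>2a$ we have $\mu_1<1/4$, and the order $T^{-a}$ is attained in the supremum over $x$, by the known $L^2$ lower bounds for smooth observables \cite{FlaFo,BuFo}. By Theorem \ref{thm:optimal}-(iii), the factor $\sqrt{1+\log T}$ in part (ii) cannot be replaced by a constant. We do not know whether it is sharp.

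\section{Reduction to a Green operator}\label{sec:reduction}

The identities of this section are a rearrangement of the solution formulas of \cite{Bur,Rav}. We prove them in the form we need.

For a finite complex measure $k$ on $\R$, of total variation $\|k\|_1$, and a smooth function $f$, set
\[
k*f=\int_\R f\circ\phi_{-\tau}\diff k(\tau).
\]
We identify integrable functions with measures, and take their derivatives in the sense of distributions. The map $f\mapsto k*f$ preserves each $H_\mu$, and $\|k*f\|\leq\|k\|_1\|f\|$. If $k'$ is also a finite measure, then $k*Xf=k'*f$. If $k$ has compact support, then $k*f$ is smooth and, by \eqref{eq:comm},
\begin{equation}\label{eq:conv}
X(k*f)=k*Xf,\qquad U(k*f)=(e^\tau k)*Uf,\qquad V(k*f)=(e^{-\tau}k)*Vf.
\end{equation}
Let $P_\mu k=k''+k'+\mu k$. We will use the identity
\begin{equation}\label{eq:adjoint}
(e^\tau k)''-(e^\tau k)'+\mu e^\tau k=e^\tau P_\mu k.
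\end{equation}

Define the kernels
\[
k_\mu(\tau)=
\begin{cases}
-\mathbf 1_{\tau>0}\,e^{-\tau/2}\,\dfrac{\sinh(\nu\tau/2)}{\nu/2}&\text{if }\mu>0,\\[2mm]
\frac12e^{-|\tau|}&\text{if }\mu=0,\\[1mm]
\nu^{-1}\min\{e^{-n\tau},e^{(n-1)\tau}\}&\text{if }\mu=n-n^2,\ n\geq2,
\end{cases}
\]
where the fraction is read as $\tau$ when $\nu=0$. They are continuous, and
\begin{equation}\label{eq:fundamental}
P_\mu k_\mu=-\delta_0\quad(\mu\neq0),\qquad P_0k_0=-\delta_0+\mathbf 1_{\tau<0}\,e^{\tau}.
\end{equation}
Uniformly in $\mu\in\Spec(\square)$, we have
\begin{equation}\label{eq:kernel}
\br\mu\,|k_\mu(\tau)|+|k_\mu'(\tau)|\leq C(1+|\tau|)e^{-a|\tau|}\qquad(\tau\neq0).
\end{equation}
Indeed, the fraction is bounded in modulus by $\min\{\tau,2/|\nu|\}$ for $\mu\geq1/4$, and by $\tau e^{\nu\tau/2}$ for $0<\mu<1/4$. For $\mu<0$ we have $\nu=2n-1\geq\br\mu$.

For a smooth function $f$ with finitely many nonzero components, we define the \emph{Green operator} by
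\[
\cG f=\sum_\mu k_\mu*Vf_\mu .
\]
The function $\cG f$ is continuous. Formally, $\cG=-(X^2+X+\square)^{-1}V$ on the orthogonal complement of $H_0$, and $\cG=(1-X^2)^{-1}V$ on $H_0$. We set
\begin{equation}\label{eq:beta}
\beta_f(x,T)=\int_0^Tf(h_tx)\diff t-\cG f(h_Tx)+\cG f(x).
\end{equation}

\subsection{Positive Casimir parameters}

\begin{proposition}\label{prop:positive}
Let $\mu\in\sigma_+$ and let $f\in H_\mu$ be smooth. There are continuous functions $\cD_\mu^\pm f$ such that, for all $x\in M$ and $T>0$, the quotient $\beta_f(x,T)/T$ equals the term of \eqref{eq:expansion} with index $\mu$. They satisfy
\[
\cD^\pm_\mu(Uf)=0,\qquad \cD^-_\mu(Xf)=\tfrac{1-\nu}2\,\cD^-_\mu f.
\]
Furthermore, $\cD^\pm_\mu f=\beta_{\cS^\pm_\mu f}(\cdot,1)$, where
\[
\cS^\pm_\mu f=c^\pm_\mu f+d^\pm_\mu\,f\circ\phi_{-1/\br\mu}
\]
and the constants $c^\pm_\mu$, $d^\pm_\mu$ are bounded independently of $\mu$.
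\end{proposition}

\begin{proof}
For smooth $\ell\in H_\mu$, equations \eqref{eq:casimir} and \eqref{eq:fundamental} give
\[
\cG U\ell=-k_\mu*(X^2+X+\mu)\ell=-(P_\mu k_\mu)*\ell=\ell .
\]
Hence $\beta_{U\ell}=0$. Fix $y\in M$ and let $B(t)=\beta_{f\circ\phi_{-t}}(y,1)$. By \eqref{eq:casimir} and \eqref{eq:comm},
\[
\big((X^2-X+\mu)f\big)\circ\phi_{-t}=-e^{-t}\,U(Vf\circ\phi_{-t}),
\]
and therefore $B''+B'+\mu B=0$. We define $\cD^\pm_\mu f(y)$ by
\[
B(t)=
\begin{cases}
e^{-\frac{1+\nu}2t}\,\cD^+_\mu f(y)+e^{-\frac{1-\nu}2t}\,\cD^-_\mu f(y)&\text{if }\mu\neq1/4,\\
e^{-\frac t2}\big(\cD^+_\mu f(y)+t\,\cD^-_\mu f(y)\big)&\text{if }\mu=1/4.
\end{cases}
\]
By \eqref{eq:comm} we have $\cG(f\circ\phi_{-t})=e^{-t}(\cG f)\circ\phi_{-t}$, and so $B(t)=e^{-t}\beta_f(\phi_{-t}y,e^t)$. The choice $y=x_T$, $t=\log T$ gives the first claim. Replacing $f$ by $Uf$ replaces $B$ by $0$, and replacing $f$ by $Xf$ replaces $B$ by $-B'$. This gives the second claim.

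Finally, let $\tau=1/\br\mu$. For $\mu\neq1/4$,
\[
\cD^\pm_\mu f(y)=\pm\frac{e^{\pm\nu\tau/2}B(0)-e^{\tau/2}B(\tau)}{2\sinh(\nu\tau/2)} .
\]
The denominator never vanishes, because for $\mu>1/4$ we have $|\nu|\tau/2=\sqrt{(\mu-1/4)/(\mu+1)}\in(0,1)$. Its modulus tends to $2\sin1$ as $\mu\to\infty$, so it is bounded below on the discrete set $\sigma_+\setminus\{1/4\}$. For $\mu=1/4$, the two coefficients are $B(0)$ and $(e^{\tau/2}B(\tau)-B(0))/\tau$.
\end{proof}

\subsection{The discrete series}

\begin{proposition}\label{prop:discrete}
Let $f\in H_\mu$ be smooth. If $\mu<0$, then $\beta_f=0$. If $\mu=0$, then, with $g=\cG f$,
\[
\beta_f(x,T)=T\vol(f)+\int_0^\infty\big(g(\phi_th_Tx)-g(\phi_tx)\big)\diff t .
\]
\end{proposition}

\begin{proof}
We may assume that $\vol(f)=0$. Write $\mu=n-n^2$ with $n\geq1$, and let
\[
I(\tau)=\int_0^Tf(\phi_{-\tau}h_tx)\diff t,\qquad G(\tau)=Vf(\phi_{-\tau}h_Tx)-Vf(\phi_{-\tau}x).
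\]
By \eqref{eq:casimir} and \eqref{eq:comm}, we have $P_\mu I=-e^{-\tau}G$. Also, $G(\tau)=O(\min\{1,e^\tau\})$.

Let $\kappa(\tau)=\nu^{-1}\min\{e^{-n\tau},e^{(n-1)\tau}\}$, so that $P_\mu\kappa=-\delta_0$. We integrate by parts and use \eqref{eq:adjoint} to get
\[
\int_\R\kappa\,G\diff\tau=-\int_\R e^\tau\kappa\,P_\mu I\diff\tau=I(0).
\]
Let us check that the boundary terms vanish. The functions $I$ and $I'$ are bounded, while $e^\tau\kappa$ and its derivative tend to zero, except when $n=1$ and $\tau\to+\infty$. In that case $e^\tau\kappa=1$, and $I(\tau),I'(\tau)\to0$ by unique ergodicity, since $f$ and $Xf$ have zero average.

If $n\geq2$, then $\kappa=k_\mu$, and we are done. If $n=1$, then $\kappa(\tau)=k_0(\tau)+\int_0^\infty k_0(\tau+t)\diff t$, and the claim follows from Fubini's theorem.
\end{proof}

Together, the two propositions prove \eqref{eq:expansion} for every smooth $f$ with finitely many nonzero components, with
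\begin{equation}\label{eq:defs}
g=\cG f_0,\qquad \cR f(x,T)=\cG f(h_Tx)-\cG f(x).
\end{equation}

\section{Pointwise bounds for the Green operator}\label{sec:green}

For $\lambda\geq1$ and $m\in\{2,3\}$, we use the norms
\[
\|f\|_{\lambda,m}^2=\sum_{i=0}^m\lambda^{-2i}\sum_{Z_1,\dots,Z_i\in\{U,X,V\}}\|Z_1\cdots Z_if\|^2 .
\]
The spaces $H_\mu$ are mutually orthogonal for these norms. By \eqref{eq:comm}, we have $\|f\circ\phi_\tau\|_{\lambda,m}\leq C\|f\|_{\lambda,m}$ for $|\tau|\leq1$. The usual Sobolev inequality in dimension three reads
\begin{equation}\label{eq:sobolev}
\|f\|_\infty\leq C\lambda^{3/2}\|f\|_{\lambda,2}.
\end{equation}

\subsection{A Sobolev inequality on thin boxes}

We need two elementary facts. First, for a smooth function $\ell$ on $\R$ and $R\geq1$,
\begin{equation}\label{eq:oned}
|\ell(0)|^2\leq CR\int_{-1/R}^{1/R}\big(|\ell|^2+R^{-2}|\ell'|^2\big).
\end{equation}
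Second, since $M$ is compact, the map $(s,t,r)\mapsto h^{\mathrm u}_r\phi_th_sx$ sends the Lebesgue measure on $[-1,1]^3$ to a measure bounded by $C\vol$, uniformly in $x$. Applying \eqref{eq:oned} along $V$, we obtain, for smooth $\ell$ on $M$,
\begin{equation}\label{eq:surface}
R\int_{-1}^1\int_{-1/R}^{1/R}|\ell(\phi_th_sx)|^2\diff t\diff s\leq CR^2\big(\|\ell\|^2+R^{-2}\|V\ell\|^2\big).
\end{equation}
Applying \eqref{eq:oned} along $X$, and then \eqref{eq:surface} to $\ell$ and $X\ell$, we obtain the trace inequality
\begin{equation}\label{eq:trace}
\Big(\int_0^1|\ell(h_sx)|^2\diff s\Big)^{1/2}\leq C\lambda\|\ell\|_{\lambda,2}\qquad(\lambda\geq1).
\end{equation}

The next lemma is a Sobolev inequality on a box with sides $\lambda/R$, $1/R$ and $1/\lambda$ in the directions $U$, $X$ and $V$.

\begin{lemma}\label{lem:box}
Let $R,\lambda\geq1$, let $q\in\sC^\infty(M)$, and set
\[
N(q)=\sum_{i=0}^1\lambda^{-i}\Big(R\|V^iq\|+\lambda\|V^iUq\|+R^{-1}\|V^iX^2q\|\Big).
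\]
Then $\|q\|_\infty\leq CN(q)$, and $\|q\circ h_T-q\|_\infty\leq C(TR/\lambda)^{1/8}N(q)$ for all $T>0$.
\end{lemma}

\begin{proof}
Replace $q$ by $q\circ\phi_{\log(R/\lambda)}$, the time $T$ by $TR/\lambda$, and $\lambda$ by $R$. By \eqref{eq:comm}, neither side of either inequality changes. So we may assume that $\lambda=R$.

Fix $x$, and let $\Psi(s,t)=q(\phi_{t/R}h_sx)$ on $Q=[-1,1]^2$. Then
\[
\partial_s\Psi=e^{-t/R}\,Uq(\phi_{t/R}h_sx),\qquad \partial_t^2\Psi=R^{-2}\,X^2q(\phi_{t/R}h_sx).
\]
Applying \eqref{eq:surface} to $q$, $Uq$ and $X^2q$, we get
\[
\|\Psi\|_{L^2(Q)}+\|\partial_s\Psi\|_{L^2(Q)}+\|\partial_t^2\Psi\|_{L^2(Q)}\leq CN(q).
\]
The same bound holds for $\partial_t\Psi$, by interpolation in $t$. Hence it holds for $\zeta\Psi$ in place of $\Psi$, where $\zeta$ is a fixed cutoff supported in $Q$ and equal to $1$ on $[-\frac12,\frac12]^2$. Now
\[
\iint_{\R^2}\frac{(1+|\xi|)^{1/4}}{1+\xi^2+\omega^4}\diff\omega\diff\xi\leq C\int_\R(1+|\xi|)^{-5/4}\diff\xi<\infty .
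\]
By Plancherel's theorem and the Cauchy--Schwarz inequality,
\[
\iint_{\R^2}(1+|\xi|)^{1/8}\,|\widehat{\zeta\Psi}(\xi,\omega)|\diff\omega\diff\xi\leq CN(q).
\]
Fourier inversion gives $|\Psi(0,0)|\leq CN(q)$, and $|\Psi(T,0)-\Psi(0,0)|\leq CT^{1/8}N(q)$ for $T\leq1/2$. For $T>1/2$, the second inequality of the lemma follows from the first.
\end{proof}

\subsection{One dyadic block of Casimir parameters}

For a continuous function $k$ supported in $[-1,1]$, define
\[
[k]_\mu=\br\mu\,\|k\|_1+\|k'\|_1+\|P_\mu k\|_1 .
\]
Then $\|k''\|_1\leq C\br\mu\,[k]_\mu$. Since $P_\mu(e^{-\tau}k)=e^{-\tau}(P_\mu k-2k')$, we also have $[e^{-\tau}k]_\mu\leq C[k]_\mu$.

\begin{proposition}\label{prop:block}
Let $R,\lambda\geq1$, and let $f$ be a smooth function such that $f_\mu=0$ unless $R\leq\br\mu<2R$. For each such $\mu$, let $\kappa_\mu$ be continuous, supported in $[-1,1]$, with $[\kappa_\mu]_\mu\leq1$. Then $q=\sum_\mu\kappa_\mu*Vf_\mu$ satisfies, for all $T>0$,
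\begin{align*}
\|q\|_\infty&\leq C\lambda\|f\|_{\lambda,2},\\
\|q\circ h_T-q\|_\infty&\leq C(TR/\lambda)^{1/8}\,\lambda\|f\|_{\lambda,2},\\
\|q\|_{\sC^1}&\leq C\lambda^2\|f\|_{\lambda,3}.
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{eq:conv}, \eqref{eq:casimir} and \eqref{eq:adjoint},
\begin{equation}\label{eq:key}
Uq=-\sum_\mu(e^\tau\kappa_\mu)*(X^2-X+\mu)f_\mu=-\sum_\mu(e^\tau P_\mu\kappa_\mu)*f_\mu .
\end{equation}
The right-hand side involves no derivative of $f$. We also have $X^2q=\sum_\mu\kappa_\mu''*Vf_\mu$. Applying $V$ to any of these sums multiplies each measure by $e^{-\tau}$ and replaces $f_\mu$ by $Vf_\mu$. In each sum the terms are mutually orthogonal. Therefore, for $i=0,1$,
\[
\|V^iq\|\leq CR^{-1}\|V^{i+1}f\|,\qquad \|V^iUq\|\leq C\|V^if\|,\qquad \|V^iX^2q\|\leq CR\|V^{i+1}f\|.
\]
Thus $N(q)\leq C\lambda\|f\|_{\lambda,2}$, and Lemma \ref{lem:box} gives the first two inequalities.

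For the third, note that
\[
Vq=\sum_\mu(e^{-\tau}\kappa_\mu)*V(Vf_\mu),\qquad Xq=\sum_\mu\kappa_\mu*V(Xf_\mu-f_\mu).
\]
By the first inequality, both functions are bounded by $C\lambda^2\|f\|_{\lambda,3}$. Finally, \eqref{eq:key} gives $\|Uq\|_{\lambda,2}\leq C\|f\|_{\lambda,2}$, and we conclude by \eqref{eq:sobolev}.
\end{proof}

\subsection{Summing the blocks}

Let $\theta=a/4\leq1/8$. Put $\Omega(T)=T^\theta$ for $0<T\leq1$, and $\Omega(T)=\sqrt{1+\log T}$ for $T\geq1$.

\begin{proposition}\label{prop:green}
Let $\lambda=2^j$ with $j\geq0$, and let $f$ be a smooth function such that $f_\mu=0$ whenever $\br\mu\geq2\lambda$. Then, for $T>0$ and $0<\alpha<a$,
\begin{align}
\|\cG f\circ h_T-\cG f\|_\infty&\leq C\,\Omega(T)\,\lambda\|f\|_{\lambda,2},\label{eq:G1}\\
\|\cG f_0\|_\infty&\leq C\lambda\|f_0\|_{\lambda,2},\label{eq:G2}\\
\|\cG f\|_{\sC^\alpha}&\leq C\sqrt{1+j}\;\lambda^{1+\alpha}\|f\|_{\lambda,3}.\label{eq:G3}
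\end{align}
\end{proposition}

\begin{proof}
For $R=1,2,4,\dots,\lambda$, let $f^R$ be the sum of the components $f_\mu$ with $R\leq\br\mu<2R$. Choose $\chi\in\sC^\infty_c(-1,1)$ whose integer translates sum to $1$. For $m\in\Z$, let $k_{\mu,m}(\tau)=\chi(\tau)k_\mu(\tau+m)$. Then
\[
\cG f^R=\sum_{m\in\Z}q_{R,m}\circ\phi_{-m},\qquad\text{where}\qquad q_{R,m}=\sum_{R\leq\br\mu<2R}k_{\mu,m}*Vf_\mu .
\]
From the identity $P_\mu(\chi k)=\chi P_\mu k+2\chi'k'+(\chi''+\chi')k$, together with \eqref{eq:fundamental} and \eqref{eq:kernel}, we get
\[
[k_{\mu,m}]_\mu\leq\rho_m:=C(1+|m|)e^{-a|m|}.
\]
We apply Proposition \ref{prop:block} to each $q_{R,m}/\rho_m$. Summing its first inequality over $m$ gives $\|\cG f^R\|_\infty\leq C\lambda\|f^R\|_{\lambda,2}$, which contains \eqref{eq:G2}.

Since $\phi_{-m}\circ h_T=h_{e^mT}\circ\phi_{-m}$, its first two inequalities give
\begin{align*}
\|\cG f^R\circ h_T-\cG f^R\|_\infty&\leq C\lambda\|f^R\|_{\lambda,2}\sum_m\rho_m\min\{1,(e^mTR/\lambda)^{\theta}\}\\
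&\leq C\lambda\|f^R\|_{\lambda,2}\min\{1,(TR/\lambda)^\theta\}.
\end{align*}
We have $\sum_R\|f^R\|^2_{\lambda,2}=\|f\|_{\lambda,2}^2$ and $\sum_R\min\{1,(TR/\lambda)^{2\theta}\}\leq C\,\Omega(T)^2$. So \eqref{eq:G1} follows from the Cauchy--Schwarz inequality.

Finally, $\phi_{-m}$ is $e^{|m|}$-Lipschitz. Interpolating between the first and third inequalities of Proposition \ref{prop:block}, we get
\[
\|q_{R,m}\circ\phi_{-m}\|_{\sC^\alpha}\leq C\rho_me^{\alpha|m|}\lambda^{1+\alpha}\|f^R\|_{\lambda,3}.
\]
This is summable in $m$ because $\alpha<a$. There are $j+1$ values of $R$, so the Cauchy--Schwarz inequality gives \eqref{eq:G3}.
\end{proof}

\section{The asymptotic expansion}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}, parts (i)--(iii)}

Suppose first that $f=\Pi_jf$, and put $\lambda=2^j$. Then $f$ is smooth, and $\|f\|_{\lambda,3}\leq C\|f\|$ by elliptic regularity. The operators
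\[
\Delta-\square=-\tfrac12(U-V)^2,\qquad \Delta+\square=-2X^2-\tfrac12(U+V)^2
\]
are non-negative, so $f_\mu=0$ whenever $\br\mu\geq2\lambda$. Thus Proposition \ref{prop:green} applies to $f$, and \eqref{eq:expansion} holds with the definitions \eqref{eq:defs}.

By \eqref{eq:trace} and \eqref{eq:G1}, for $T\geq1$,
\[
|A_f(x,T)|\leq C\lambda\|f\|,\qquad |\cR f(x,T)|\leq C\sqrt{1+\log T}\,\lambda\|f\|.
\]
By \eqref{eq:G1} and \eqref{eq:G2} applied to $f_0$, we have $\|g\|_\infty\leq C\lambda\|f_0\|$ and
\[
|g(\phi_th_Tx)-g(\phi_tx)|\leq C\lambda\|f_0\|\min\{1,(Te^{-t})^\theta\}.
\]
Integrating over $t\geq0$ gives $|\cW f(x,T)|\leq C(1+\log T)\lambda\|f_0\|$.

We now estimate all the coefficients at once. Given complex numbers $\epsilon_\mu$ of modulus one, let
\[
F=\sum_{\mu\in\sigma_+}\epsilon_\mu\,\cS^\pm_\mu f_\mu .
\]
By orthogonality, $\|F\|_{\lambda,3}\leq C\|f\|$, and Proposition \ref{prop:green} applies to $F$. By Proposition \ref{prop:positive},
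\[
\sum_\mu\epsilon_\mu\cD^\pm_\mu f=\beta_F(\cdot,1)=A_F(\cdot,1)-\cG F\circ h_1+\cG F .
\]
By \eqref{eq:trace} and \eqref{eq:G1}, this function is bounded by $C\lambda\|f\|$. Choosing the $\epsilon_\mu$ according to the point $x$, we obtain
\begin{equation}\label{eq:coeff}
\sup_{x\in M}\ \sum_\mu|\cD^\pm_\mu f(x)|\leq C\lambda\|f\|.
\end{equation}
Applying \eqref{eq:trace} to $UF$, $XF$ and $VF$ gives $\|A_F(\cdot,1)\|_{\sC^1}\leq C\lambda^2\|f\|$. By interpolation and \eqref{eq:G3},
\[
\|\beta_F(\cdot,1)\|_{\sC^\alpha}\leq C\sqrt{1+j}\;\lambda^{1+\alpha}\|f\|\qquad(0<\alpha<a).
\]
Choosing the $\epsilon_\mu$ according to the pair $x,y$, we obtain
\begin{equation}\label{eq:coeffholder}
\sum_\mu|\cD^\pm_\mu f(x)-\cD^\pm_\mu f(y)|\leq C\sqrt{1+j}\;\lambda^{1+\alpha}\|f\|\,d(x,y)^\alpha .
\end{equation}

For a general $f\in\cB$, we write \eqref{eq:expansion} for each $\Pi_jf$ and sum over $j$. By the bounds above, every term converges absolutely and uniformly on $M\times[1,T_0]$, for each $T_0$. This shows that $A_f$ has a continuous representative, and it proves \eqref{eq:expansion}, (i) and (ii). The series in (i) converges uniformly because each $\Pi_jf$ contributes to only finitely many $\mu$.

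If $f\in W^s$ and $\alpha<s-1$, then $\sum_j\sqrt{1+j}\;2^{j(1+\alpha)}\|\Pi_jf\|\leq C\|f\|_{W^s}$. Hence (iii) follows from \eqref{eq:G3} and \eqref{eq:coeffholder}, with $w=\sum_j\cG\Pi_jf$. \qed

\begin{remark}\label{rem:sup}
By \eqref{eq:coeff}, we have $\|\cD^\pm_\mu\Pi_jf\|_\infty\leq C2^j\|\Pi_jf_\mu\|$. By Weyl's law, only $O(4^j)$ values of $\mu$ contribute. Hence $\sum_\mu\|\cD^\pm_\mu f\|_\infty\leq C\sum_j4^j\|\Pi_jf\|\leq C\|f\|_{W^s}$ for $s>2$.
\end{remark}

\subsection{The individual coefficients}

We use the following result of Flaminio and Forni \cite[Theorems 1.1 and 1.4]{FlaFo}, which is also recalled in \cite[\S1.3]{BuFo}. Let $\mu\in\sigma_+$. The distributions $D$ such that $D(f)=D(f_\mu)$ and $D(Uf)=0$ for all smooth $f$ form a finite-dimensional space. Those which also satisfy $D(Xf)=\frac{1-\nu}2D(f)$ are continuous on $W^\sigma$ for every $\sigma>\frac{1-\Re\nu}2$.

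\begin{lemma}\label{lem:finite}
Let $\mu\in\sigma_+$. For each $f\in\cB$ and each sign, there is a smooth $f^*\in H_\mu$ with $\cD^\pm_\mu f=\cD^\pm_\mu f^*$. For $\sigma>\frac{1-\Re\nu}2$, the map $\cD^-_\mu$ extends to a bounded operator from $W^\sigma$ to $\sC^0(M)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:positive}, the distributions $f\mapsto\cD^\pm_\mu f(x)$, for $x\in M$, lie in the finite-dimensional space above. Choose among them a basis $D_1,\dots,D_r$ of their span, and choose smooth $e_1,\dots,e_r\in H_\mu$ dual to it. Then
\[
\cD^\pm_\mu f=\sum_{i=1}^rD_i(f)\,\cD^\pm_\mu e_i
\]
for smooth $f$, and for $f\in\cB$ by continuity. Both claims follow, the second from the formula for $\cD^-_\mu(Xf)$ in Proposition \ref{prop:positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}-(iv)]
By Lemma \ref{lem:finite}, we may assume that $f$ is smooth and lies in $H_\mu$. For such $f$, \cite[Theorem 1]{Rav} gives an expansion of the same form, with remainder $O((1+\log T)/T)$, whose coefficients have the stated H\"older exponents. Fix $y=x_T$ and let $t=\log T$ vary. The difference between the main terms of the two expansions solves $P_\mu B=0$ and is $O((1+t)e^{-t})$. The characteristic roots have real part greater than $-1$, so this difference vanishes. This proves the H\"older continuity.

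Now let $\mu\neq1/4$, $D=\cD^\pm_\mu f$ and $z=\frac{1\mp\nu}2$. The proof of Proposition \ref{prop:positive} shows that
\[
\beta_{\cS^\pm_\mu f}(x,T)=T^zD(x_T)\qquad(T>0).
\]
By \eqref{eq:beta}, the left-hand side is an additive cocycle over $h_t$ with zero average. Splitting the interval $[0,1+\tau]$ at $\tau$ and at $1$, we find
\[
D(h_\tau x)-D(x)=\tau^z\big(D(h_{1/\tau}x_\tau)-D(x_\tau)\big).
\]
The horocycle flow is mixing, so $\tau^{-\Re z}\|D\circ h_\tau-D\|\to\sqrt2\,\|D\|$ as $\tau\to0$. Hence no exponent larger than $\Re z$ is possible unless $D=0$.
\end{proof}

\section{H\"older and Lipschitz observables}\label{sec:rough}

Let $m_\mu(T)=T^{-(1-\nu)/2}$ for $0<\mu<1/4$, and $m_{1/4}(T)=T^{-1/2}\log T$. Lemma \ref{lem:finite} gives
\begin{equation}\label{eq:M}
|\cM f(x,T)|\leq C\sum_{\mu\in\sigma_+,\ \mu\leq1/4}m_\mu(T)\,\|f\|_{W^{3(1-\nu)/4}} .
\end{equation}
If $\|u\|\leq KT^{-1/2}$ and $\|u\|_{W^1}\leq K$, then $\|u\|_{W^\sigma}\leq KT^{-(1-\sigma)/2}$ for $0\leq\sigma\leq1$. For such $u$, we therefore have
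\begin{equation}\label{eq:Msmall}
\sqrt T\,|\cM u(x,T)|\leq CK(1+\log T)\,T^{-a/4}.
\end{equation}

The lower bounds come from the following test functions.

\begin{lemma}\label{lem:test}
There is $c_0>0$ with the following property. Let $x\in M$, $T\geq1$ and $\epsilon=c_0T^{-1/2}$. There is a smooth function $b\colon M\to[0,\epsilon]$ which vanishes on $\{h_tx:0\leq t\leq T\}$, equals $\epsilon$ outside a set of volume at most $1/4$, and satisfies $\|b\|_{\sC^i}\leq C\epsilon^{1-i}$ for $i=0,1,2$.
\end{lemma}

\begin{proof}
The orbit segment is covered by $2T/\epsilon$ balls of radius $\epsilon$. So its $3\epsilon$-neighbourhood has volume at most $CT\epsilon^2$, which is at most $1/4$ if $c_0$ is small. Take $\epsilon$ times the indicator function of the complement of the $2\epsilon$-neighbourhood, and convolve it on the group with a bump function supported in the ball of radius $\epsilon$.
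\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
The function $b$ of Lemma \ref{lem:test} satisfies $A_b(x,T)=0$ and $\vol(b)\geq3\epsilon/4$. For $0<\alpha\leq1$, its $\alpha$-H\"older norm is at most $C\epsilon^{1-\alpha}$. This proves both lower bounds.

For the upper bounds, choose $J\geq0$ with $2^J\leq\sqrt T<2^{J+1}$. Let $0<\alpha<1$ and $\|f\|_{\sC^\alpha}\leq1$. By mollifying at the scales $2^{-j}$, we obtain a smooth function $F=\sum_{j=0}^Ju_j$ with
\[
\|f-F\|_\infty\leq C2^{-J\alpha},\qquad \|u_j\|_\infty\leq C2^{-j\alpha},\qquad \|u_j\|_{\sC^2}\leq C2^{j(2-\alpha)} .
\]
By interpolation, $\|F\|_\cB\leq C2^{J(1-\alpha)}$, and $\|F\|_{W^\sigma}\leq C+C(1+J)2^{J(\sigma-\alpha)}$ for $0\leq\sigma\leq1$. Since $\cB$ is admissible,
\[
|A_f(x,T)-\vol(f)|\leq CT^{-\alpha/2}+|\cM F(x,T)|.
\]
By \eqref{eq:M}, the last term is at most
\[
C\sum_{\mu\in\sigma_+,\ \mu\leq1/4}\Big(m_\mu(T)+(1+\log T)^2\,T^{-\frac{1-\nu}8}\,T^{-\frac\alpha2}\Big)\leq CT^{-\min\{\alpha/2,\,a\}} .
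\]
This proves (i).

Now let $\|f\|_{\mathrm{Lip}}\leq1$, and let $F$ be its mollification at scale $2^{-J}$. Then
\[
\|f-F\|_\infty\leq C2^{-J},\qquad \|F\|_{\sC^1}\leq C,\qquad \|F\|_{\sC^2}\leq C2^J.
\]
By \eqref{eq:Msmall}, we have $|\cE(f-F)(x,T)|\leq C$. Splitting the sum that defines $\|F\|_\cB$ at $j=J$, we get
\[
|\cE F(x,T)|\leq C\|F\|_\cB\leq C\sqrt{1+J}\,\|F\|_{W^1}+C2^{-J}\|F\|_{W^2}\leq C\sqrt{1+\log T}.
\]
This proves (ii).
\end{proof}

\section{Optimality of the regularity}\label{sec:optimal}

\subsection{The failure in $\sC^1$}

For $\alpha>1$, the space $\sC^\alpha$ embeds in $\cB$, so it is admissible. For $\alpha<1$, it contains $\sC^1$. It therefore suffices to treat $\sC^1$ in order to prove Theorem \ref{thm:optimal}-(iii). All observables in this subsection are real-valued.

Let $\vartheta(T)=(T^{\nu/2})_{\mu\in\sigma_+,\,\mu>1/4}$. This is a point of an infinite product of circles. Let $\mathbb T$ be the closure of the subgroup $\{\vartheta(T):T>0\}$. For smooth $f$, define
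\[
\Phi_f(y,\vartheta)=\Re\Big(\varepsilon_0\,\cD^+_{1/4}f(y)+\sum_{\mu>1/4}\big(\overline{\vartheta_\mu}\,\cD^+_\mu f(y)+\vartheta_\mu\,\cD^-_\mu f(y)\big)\Big),\qquad \mathfrak m(f)=\max_{M\times\mathbb T}\Phi_f .
\]
By Theorem \ref{thm:main}, the function $\Phi_f$ is continuous on $M\times\mathbb T$, and there is $\eta>0$ such that
\begin{equation}\label{eq:almost}
\big|\cE f(x,T)-\Phi_f(x_T,\vartheta(T))\big|\leq CT^{-\eta}\|f\|_\cB .
\end{equation}

The geodesic flow is mixing, and translation by $\vartheta(e^t)$ is an ergodic flow on $\mathbb T$. So their product is ergodic. The product also commutes with all translations of $\mathbb T$. Hence, for almost every $x$, the curve $(x_T,\vartheta(T))$ accumulates at every point of $M\times\mathbb T$ as $T\to\infty$. We call such points $x$ \emph{typical}. By \eqref{eq:almost},
\begin{equation}\label{eq:limsup}
\limsup_{T\to\infty}\cE f(x,T)=\mathfrak m(f)\qquad\text{for every typical $x$ and every smooth $f$.}
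\end{equation}

The next lemma increases $\mathfrak m(f)$ by an amount of order $\delta$, at a cost of order $\delta^2$.

\begin{lemma}\label{lem:step}
There is $c>0$ with the following property. Let $0<\delta\leq1/4$, and let $f$ be smooth, with $\|\nabla f\|_\infty\leq1$ and $\|\nabla f\|^2\leq1/8$. Then there is a smooth function $f^*$ such that
\[
\|\nabla f^*\|_\infty\leq1,\qquad \|\nabla f^*\|^2\leq\|\nabla f\|^2+2\delta^2,\qquad \mathfrak m(f^*)\geq\mathfrak m(f)+c\delta .
\]
\end{lemma}

\begin{proof}
Choose a smooth $\psi\colon M\to[0,1]$, equal to $1$ on $\{|\nabla f|\leq1/2\}$ and supported in $\{|\nabla f|<3/4\}$. By Chebyshev's inequality, $\psi=1$ on a set of volume at least $1/2$.

Fix a typical point $x$. Let $T\to\infty$ along a sequence on which $\Phi_f(x_T,\vartheta(T))\to\mathfrak m(f)$. Take $b$ and $\epsilon$ from Lemma \ref{lem:test}, and fix $c_1>0$, depending only on $\Gamma$, such that $c_1\|\nabla b\|_\infty\leq1/2$. Set
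\[
u=-c_1\psi b,\qquad f^*=f+\delta u .
\]
In what follows, the implied constants may depend on $f$ and $\psi$, but not on $T$.

For large $T$ we have $\|\nabla u\|_\infty\leq1/2+O(\epsilon)\leq1$. Since $u$ is supported where $|\nabla f|<3/4$, this gives $\|\nabla f^*\|_\infty\leq1$. Integration by parts gives $\langle\nabla f,\nabla u\rangle=O(\epsilon)$. Hence $\|\nabla f^*\|^2\leq\|\nabla f\|^2+2\delta^2$ for large $T$.

Next, $A_u(x,T)=0$, while $-\vol(u)\geq c_1\epsilon/4$, because $\psi b=\epsilon$ on a set of volume at least $1/4$. We also have $\|u\|=O(\epsilon)$, $\|u\|_{W^1}=O(1)$ and $\|u\|_{W^2}=O(1/\epsilon)$, so that $\|u\|_\cB=O(1)$. By \eqref{eq:Msmall} and \eqref{eq:almost},
\[
\Phi_u(x_T,\vartheta(T))=\cE u(x,T)+o(1)\geq c_0c_1/4+o(1).
\]
Since $\Phi_{f^*}=\Phi_f+\delta\Phi_u$, we obtain $\mathfrak m(f^*)\geq\mathfrak m(f)+c_0c_1\delta/8$ for large $T$.
\end{proof}

Starting from $f=0$, we can apply Lemma \ref{lem:step} at least $1/(16\delta^2)$ times. After subtracting the mean, which does not change $\mathfrak m$, we obtain smooth functions $f_\delta$ with
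\[
\|f_\delta\|_{\sC^1}\leq C,\qquad \mathfrak m(f_\delta)\geq c/\delta .
\]
By \eqref{eq:limsup}, the space $\sC^1$ is not admissible.

For $N\geq1$, consider the set
\[
\mathcal O_N=\Big\{f\in\sC^1(M):\ \vol\big\{x:\sup_{T\geq1}|\cE f(x,T)|>N\big\}>1-1/N\Big\}.
\]
It is open, by Fatou's lemma and the continuity of $f\mapsto\cE f(x,T)$ on $\sC^1$. It is also dense. Indeed, if $f$ is smooth then $\cE f$ is bounded, so \eqref{eq:limsup} shows that $f+\sqrt\delta\,f_\delta\in\mathcal O_N$ for all small $\delta$. For $f$ in the residual set $\bigcap_N\mathcal O_N$, the continuous function $T\mapsto\cE f(x,T)$ is unbounded for almost every $x$. This proves Theorem \ref{thm:optimal}-(iii). \qed

\subsection{Sobolev and Besov spaces}

We first prove the positive statement in Theorem \ref{thm:optimal}-(i). If $p\geq2$ and $s>1$, then $W^{s,p}\subset W^s$, and Theorem \ref{thm:main} applies.

Let $1<p<2$. Take $\chi\in\sC^\infty_c(\R)$ with integral $1$, supported in a small interval around $0$. Put $\chi_1(t)=\int_{-\infty}^t\chi-\mathbf 1_{t>0}$, and define
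\[
\tilde f=\int_\R\chi(t)\,f\circ h_t\diff t,\qquad v=\int_\R\chi_1(t)\,f\circ h_t\diff t .
\]
Then $f=\tilde f+Uv$. We claim that
\begin{equation}\label{eq:smoothing}
\|\tilde f\|_{W^{s+1-2/p}}\leq C\|f\|_{W^{s,p}}\qquad(s\geq2/p),
\end{equation}
and that, if $s>2/p$, some H\"older norm of $v$ is at most $C\|f\|_{W^{s,p}}$.

By a partition of unity, we may work in flow box coordinates $(t,z)\in\R\times\R^2$ in which $U=\partial_t$. There $f\in L^p(\R;W^{s,p}(\R^2))$, and $W^{s,p}(\R^2)\subset W^{s+1-2/p}(\R^2)$. Thus $\tilde f$ is a smooth, compactly supported function of $t$ with values in $W^{s+1-2/p}(\R^2)$, which gives \eqref{eq:smoothing}. If $s>2/p$, then $W^{s,p}(\R^2)$ embeds in a H\"older space. Moreover $\chi_1$ is compactly supported and has bounded variation, so its translates are H\"older continuous in $L^{p/(p-1)}(\R)$. The claim about $v$ follows.

For $s>2/p$, we now apply Theorem \ref{thm:main} to $\tilde f$ and add $v$ to the function $w$. This gives the expansion for $f$. For smooth $f$ it agrees with the earlier definition of the coefficients, since $\cD^\pm_\mu(Uv)=0$.

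We turn to the negative statements. If $s\leq1$, then $\sC^1\subset W^{s,p}$, so $W^{s,p}$ is not admissible. It remains to exclude $W^{2/p,p}$ for $1<p<2$, which also excludes all smaller values of $s$, and $B^1_{2,q}$ for $q>1$.

On each of these spaces, $f\mapsto\cM f(x,1)$ is bounded. For $B^1_{2,q}$ this follows from \eqref{eq:M}. For $W^{2/p,p}$ it follows from \eqref{eq:M}, \eqref{eq:smoothing} and the identity $\cM f=\cM\tilde f$. So, if one of these spaces were admissible, the functional $f\mapsto\int_0^1f(h_tx)\diff t$ would be bounded on it.

Take a flow box around $h_{1/2}x$ that meets the orbit segment only along $z=0$. Test the functional on $f(t,z)=\chi(t)\varphi(z)$, with $\chi$ as above and $\varphi$ supported near $0$. We find that $|\varphi(0)|$ is bounded by a constant times the norm of $\varphi$ in $W^{2/p,p}(\R^2)$, or in $B^1_{2,q}(\R^2)$. This is impossible, since neither space embeds in $L^\infty(\R^2)$ when $p>1$ and $q>1$. The proof of Theorem \ref{thm:optimal} is complete. \qed

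\end{document}
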